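\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\setlist[enumerate]{label=\rm(\roman*)}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\hB}{\widehat B(\infty)}\newcommand{\bg}{\mathscr B}
\newcommand{\cb}{\mathbf b}\newcommand{\bR}{\mathsf R}
\newcommand{\sW}{\mathsf W}\newcommand{\hv}{\mathsf 1}
\newcommand{\tT}{\widetilde{\mathrm T}}\newcommand{\tf}{\tilde f}
\newcommand{\ep}{\varepsilon}\newcommand{\al}{\alpha}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
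\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\inn}{\mathrm{in}}\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Low}{Low}

\title[The strong Atiyah conjecture for Artin groups]
{Extended crystals and the strong Atiyah conjecture for Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Artin groups, Atiyah conjecture, Extended crystals, Hecke algebras}
\subjclass[2020]{20F36, 20C07, 17B37, 20C08}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Artin group satisfies the strong Atiyah conjecture over $\C$, and that its group algebra over any field embeds in a division ring. Both facts are deduced from the existence of a locally indicable normal subgroup with torsion-free elementary amenable quotient. The subgroup is controlled by the braid group action on an extended crystal, and the quotient is built from modules over a Hecke algebra.
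\end{abstract}

\tableofcontents

\section*{Introduction}

The \emph{strong Atiyah conjecture} for a torsion-free group $G$ asserts that, for every matrix over $\C[G]$, the kernel of the induced operator $\ell^2(G)^m\to\ell^2(G)^n$ has integral von Neumann dimension. By a theorem of Linnell \cite{Li93}, this holds exactly when the division closure of $\C[G]$ in the algebra of affiliated operators is a division ring. The conjecture is known for free groups and torsion-free elementary amenable groups (\cite{Li93}) and for locally indicable groups (\cite{JL20}). It is often much easier to prove for a subgroup of finite index than for the group itself (see \cite{FL06,FN26}).

Let $A$ be the \emph{Artin group} of a Coxeter matrix on a finite set. Linnell and Schick proved the conjecture for the classical braid groups (\cite{LS07}). It also holds when $A$ is right-angled (see \cite{LOS12}), virtually cocompact special (\cite{Sch14}) or locally indicable. For $A$ of spherical type, the pure subgroup is residually torsion-free nilpotent (\cite{Ma12}), so the conjecture holds virtually. For general $A$, torsion-freeness was obtained only in 2026, from the proof of the $K(\pi,1)$ conjecture in \cite{OA1}. To our knowledge the Atiyah conjecture has remained open, even for the Euclidean Artin groups of exceptional type.

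\smallskip

In this paper, we settle the conjecture for all Artin groups. We prove that there is an exact sequence
\[
1\longrightarrow K\longrightarrow A\longrightarrow\Gamma\longrightarrow1,
\]
in which $K$ is locally indicable and $\Gamma$ is torsion-free and elementary amenable (Theorem \ref{Thm: main}). It follows that $A$ satisfies the strong Atiyah conjecture over $\C$. It also follows that $\mathbf k[A]$ embeds in a division ring for every field $\mathbf k$ (Corollary \ref{Cor: division}), a property that can fail for groups with a finite classifying space (\cite{OA3}). Looking for torsion-free amenable quotients is the strategy of \cite{LS07}. We construct them differently, and we do not use the $K(\pi,1)$ conjecture.

We first treat the kernel, by means of the \emph{extended crystal} $\hB$ of Kashiwara and Park \cite{KP22}. Its elements are finitely supported sequences $(b_k)_{k\in\Z}$ in the crystal $B(\infty)$. Park \cite{Pa22} discovered that the Saito reflections, which are only partially defined on $B(\infty)$, become a braid group action on $\hB$ when the part removed from $b_k$ is handed on to $b_{k+1}$:
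\[
\bR_i(\cb)_k=\tf_i^{*\,\ep_i(b_{k-1})}\bigl(\tT_i(b_k)\bigr).
\]
He worked in finite type. The action was extended to Kac--Moody types, and lifted to the global basis of the bosonic extension, in \cite{KKOP2}. We map $A$ to the braid group $\bg$ of a symmetric Kac--Moody algebra, with Weyl group $W$, and show that $A$ acts freely on one orbit in $\hB$ (Theorem \ref{Thm: free}). This auxiliary result is the crystal counterpart of the detection theorem for spherical twists in \cite{OA2}. The harmonic heights and caps in its proof are taken from \cite{OA1,OA2}; the local comparison is made here by folding apartments. Reading $k$ modulo $2$ then shows that the kernel of $A\to W$ is residually torsion-free nilpotent (Proposition \ref{Prop: pure}).

We next show that a subgroup of finite index in $W$ is a retract of a subgroup of finite index in a right-angled Coxeter group (Theorem \ref{Thm: retract}). The proof adapts the canonical completion of Haglund and Wise \cite{HW08,HW10} to the Niblo--Reeves complex \cite{NR03}. That complex need not be cocompact, because of the affine parabolic subgroups (\cite{Ca06}), and we close it up along them, in the spirit of \cite{CDW12}. Closely related results on virtual embeddings and on the goodness of Coxeter groups appear in \cite{Ge24,HMV25}. We include a proof of the form that we need.

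We finally construct the quotient, which is the main new step. The retraction lets us deform the virtually unipotent representations of $W$ to the Hecke algebra with parameter $1+h$. Modulo a prime $p$, the Poincar\'e polynomials of the finite parabolic subgroups are nonzero polynomials in $h$. A computation in Tate cohomology then shows that elements of order $p$ in a fixed finite quotient of $W$ cannot keep their order in all of the deformations (Proposition \ref{Prop: no torsion}).

\medskip

The paper is arranged as follows. Section \ref{Sec: prelim} collects the results that we quote. Section \ref{Sec: orbit} studies an orbit in $\hB$, and Section \ref{Sec: pure} applies it to the pure subgroup. Section \ref{Sec: retract} constructs the retraction, and Section \ref{Sec: Hecke} the torsion-free quotient. The main theorem is proved in Section \ref{Sec: main}.

\section{Preliminaries}\label{Sec: prelim}

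\subsection{Artin groups and unfolding}\label{subsec: unfold}

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with Artin group $A=\langle\sigma_s\mid s\in S\rangle$ and Coxeter group $\sW$. For $J\subset S$, let $A_J$, $A_J^+$ and $\sW_J$ be the subgroup, submonoid and Coxeter subgroup generated by $J$. We write $\sigma_w$ for the positive lift of $w\in\sW$. We call $J$ \emph{spherical} if $\sW_J$ is finite. In that case $A_J$ is a Garside group, whose Garside element $\Delta_J$ lifts the longest element $w_J$ (\cite{BS72}). In particular, the order on a coset of $A_J$ defined by $g\preccurlyeq g'\iff g^{-1}g'\in A_J^+$ is a lattice order with finite intervals.

Put $c_{st}=2\cos(\pi/m_{st})$ for $s\ne t$. Let $C$ be the matrix with diagonal entries $2$ and off-diagonal entries $-c_{st}$. We use two standard facts on its principal submatrices.
\begin{enumerate}[label=\rm(C\arabic*)]
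\item If $J$ is spherical, then $C_J^{-1}$ has nonnegative entries and positive diagonal.
\item If $J$ is connected and $0\ne C_Jv\ge0$ for some $v\ge0$, then $J$ is spherical.
\end{enumerate}

The following unfolding is a variant of those in \cite{Cr99,HL24}. Let $\Lambda=\prod_e\{1,\dots,m_e-1\}$, where $e$ runs over the pairs $\{s,t\}$ with $3\le m_e<\infty$. Set
\[
I_s=\{s\}\times\Lambda,\qquad I=\{o\}\sqcup\bigsqcup_{s\in S}I_s,\qquad \omega_{(s,x)}=\prod_e\sin(\pi x_e/m_e)>0,
\]
and $I_J=\bigcup_{s\in J}I_s$. We define a graph on $I$. For $e=\{s,t\}$ as above, join $(s,x)$ to $(t,x')$ if $x$ and $x'$ differ only in the coordinate $e$, and there by $1$. If $m_{st}=\infty$, join $(s,x)$ to $(t,x)$ by two edges. Join $o$ to every other vertex by one edge. The resulting symmetric generalized Cartan matrix $(a_{ij})$ satisfies
\begin{equation}\label{Eq: weights}
\sum_{i\in I_s}|a_{ij}|\,\omega_i=c_{st}\,\omega_j\qquad\text{for $j\in I_t$ and $s\ne t$}.
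\end{equation}
Let $W$ be its Weyl group and $\bg=\langle r_i\mid i\in I\rangle$ its braid group. If $m_{st}<\infty$, the graph on $I_s\cup I_t$ is a union of diagrams of type $A_{m_{st}-1}$. Both alternating products of $m_{st}$ blocks $I_s,I_t$ are reduced words for its longest element. Hence there is a homomorphism
\[
\theta\colon A\longrightarrow\bg,\qquad\sigma_s\longmapsto\prod_{i\in I_s}r_i.
\]

\subsection{Extended crystals}

Let $B(\infty)$ be the crystal attached to $(a_{ij})$, with highest weight element $\hv$. Let $\hB$ be the set of sequences $\cb=(b_k)_{k\in\Z}$ in $B(\infty)$ with $b_k=\hv$ for almost all $k$. The \emph{height} of $\cb$ is $\sum_k\hgt(-\wt b_k)$. We denote by $\tT_i(b)$ the Saito reflection of $\tilde e_i^{\,\ep_i(b)}b$, and put $\tT_i^*=*\circ\tT_i\circ*$. The maps
\begin{equation}\label{Eq: R}
\bR_i(\cb)_k=\tf_i^{*\,\ep_i(b_{k-1})}\tT_i(b_k),\qquad
\bR_i^{-1}(\cb)_k=\tf_i^{\,\ep_i^*(b_{k+1})}\tT_i^*(b_k)
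\end{equation}
are mutually inverse, and $r_i\mapsto\bR_i$ is an action of $\bg$ (\cite{Pa22}, \cite[Section 3]{KKOP2}).

By \cite{KS97}, $B(\infty)$ indexes the irreducible components $Z_b$ of the varieties of nilpotent modules over the preprojective algebra. A general $M\in Z_b$ has dimension vector $-\wt b$, and $\ep_i(b)$ is the multiplicity of the $i$th simple module in its head. Let $\widetilde M_i$ be the sum of the spaces $M_j$ over the edges $\{i,j\}$. The structure maps at $i$ form a complex
\[
M_i\xrightarrow{\ \out\ }\widetilde M_i\xrightarrow{\ \inn\ }M_i.
\]
The module $\Sigma_iM$ is obtained by replacing $M_i$ with $\ker(\inn)$. Its incoming map is $\out\circ\inn$ and its outgoing map is the inclusion. The functor $\Sigma_i$ is left exact. If $M$ is general in $Z_b$, then $\Sigma_iM$ is general in $Z_{\tT_i(b)}$ (\cite[Section 5]{BK12}, \cite[Section 5]{BKT14}).

\subsection{Bosonic extensions}\label{subsec: boson}

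Let $A_q(\fn)$ be the quantum unipotent coordinate ring, in the integral form spanned by the upper global basis $\{G^{\rm up}(b)\}$. Let $x_i$ be its basis element of weight $-\al_i$, so that $A_q(\fn)=\bigoplus_{a\ge0}x_i^a\ker e_i'$. The \emph{bosonic extension} is an algebra generated by copies of $A_q(\fn)$ indexed by $k\in\Z$. Multiplication in decreasing order of $k$ identifies it with their restricted tensor product. In the next statement we suppress powers of $q^{1/2}$, which will be specialized to $1$.

\begin{theorem}[\cite{KKOP1,KKOP2}]\label{Thm: KKOP}
The bosonic extension has a basis $\{G(\cb)\}_{\cb\in\hB}$ and automorphisms $T_i$ satisfying the braid relations, with the following properties.
\begin{enumerate}
\item $G(\cb)-\bigotimes_kG^{\rm up}(b_k)$ is a $\Z[q]$-linear combination of tensors of height smaller than that of $\cb$.
\item $T_i$ sends $x_i$ in the $k$th copy to $x_i$ in the $(k+1)$st copy. On $\ker e_i'$ in each copy it acts by Lusztig's symmetry $S_i$.
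\item $T_i\,G(\cb)=G(\bR_i\cb)$.
\end{enumerate}
\end{theorem}

Part (i) is the triangularity of \cite{KKOP1}, read in the height filtration. The defining relations and the involution that characterizes $G(\cb)$ respect this filtration.

\subsection{Results on group rings}

We use the following three theorems.

\begin{theorem}[\cite{JL20}]\label{Thm: JL}
Locally indicable groups satisfy the strong Atiyah conjecture over $\C$.
\end{theorem}

\begin{theorem}[\cite{Li93}, see also \cite{LS07}]\label{Thm: Linnell}
Let $K$ be a torsion-free normal subgroup of $G$ that satisfies the strong Atiyah conjecture over $\C$. If $G/K$ is torsion-free and elementary amenable, then $G$ satisfies it too.
\end{theorem}

\begin{theorem}[\cite{Sch14}]\label{Thm: Schreve}
Every homomorphism from the fundamental group of a compact special cube complex to a finite group factors through a torsion-free elementary amenable group.
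\end{theorem}

Such a fundamental group embeds in a right-angled Artin group (\cite{HW08}), so it is residually torsion-free nilpotent (\cite{DK92}). Subgroups of finite index in the commutator subgroup of a finitely generated right-angled Coxeter group are examples.

\section{A free orbit in the extended crystal}\label{Sec: orbit}

Let $\cb^o\in\hB$ have the entry $\tf_o\hv$ at $k=0$ and $\hv$ elsewhere. We turn \eqref{Eq: R} into a right action of $A$ by setting
\[
\cb(1)=\cb^o,\qquad\cb(g\sigma_s)=\prod_{i\in I_s}\bR_i\ \cb(g),
\]
and we write $\cb(g)=(b_k(g))_k$. The coefficient of $\al_o$ in $-\wt b_k(g)$ is always $\delta_{k,0}$. This section is devoted to the following theorem.

\begin{theorem}\label{Thm: free}
If $\cb(g)=\cb^o$, then $g=1$.
\end{theorem}

\begin{example}
Let $S=\{s\}$ and $n\ge1$. Then $\cb(\sigma_s^n)$ has the entry $\tT_s(\tf_o\hv)$ at $k=0$, the entry $\tf_s\hv$ for $0<k<n$, and $\hv$ elsewhere.
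\end{example}

\subsection{Support functions}

For a nilpotent module $M$, define $d(M),f\in\R^S$ by
\[
d(M)_s=\sum_{i\in I_s}\omega_i\dim M_i,\qquad f_s=\dim M_o\sum_{i\in I_s}\omega_i.
\]
Put $\Sigma_s=\prod_{i\in I_s}\Sigma_i$. For a word $\beta=s_1\cdots s_k$, put $\Sigma_\beta=\Sigma_{s_k}\circ\dots\circ\Sigma_{s_1}$.

Fix a spherical $J$. Let $p\in\R^S$ be the vector that agrees with $d(M)$ outside $J$ and is \emph{harmonic} on $J$, meaning that $(Cp)_s=f_s$ for $s\in J$. For a submodule $N$ with $M/N$ supported on $I_J$, we have $u(N):=d(N)-p\in\R^J$. The group $\sW_J$ acts on $\R^J$ by $su=u-(C_Ju)_se_s$, and on the dual space, which has the dual basis $\{\varpi_j\}$. We define a convex function on the dual space by
\[
\mu_M(x)=\max_N\,\langle x,u(N)\rangle.
\]

\begin{lemma}\label{Lem: support}\
\begin{enumerate}
\item For a reduced word $w$ in $J$ and $x=\sum x_j\varpi_j$ with all $x_j\ge0$, we have $\mu_M(wx)=\langle x,u(\Sigma_wM)\rangle$. In particular, $\mu_M$ is linear on each chamber.
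\item For any word $\beta$, we have $d(\Sigma_\beta\Sigma_sM)\le d(\Sigma_\beta\Sigma_s\Sigma_sM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\mu_M(x)=\langle x,u(M)\rangle$ for dominant $x$, it is enough to show that $\mu_{\Sigma_sM}(x)=\mu_M(sx)$ whenever $x_s\ge0$. A family of subspaces $(N_j)_{j\notin I_s}$ extends to a submodule if and only if it is stable under the arrows among these vertices and under $\out\circ\inn$ at each $i\in I_s$. This condition is the same for $M$ and for $\Sigma_sM$. The smallest extension $N$ in $M$ has $N_i=\inn(\widetilde N_i)$. The largest extension $N'$ in $\Sigma_sM$ has $N_i'=\widetilde N_i\cap\ker(\inn)$. The two dimensions add up to $\dim\widetilde N_i$, so \eqref{Eq: weights} gives $u(N')=su(N)$. As $x_s\ge0\ge(sx)_s$, the two maxima are attained on such $N'$ and $N$.

(ii) For any module $M'$, the maps $\out$ define a morphism $M'\to\Sigma_sM'$. It is injective when $M'=\Sigma_sM$. Now apply the left exact functor $\Sigma_\beta$.
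\end{proof}

\subsection{Capped cosets}

Fix an integer $a\le0$, and put
\[
L=\{g\in A\mid b_k(g)=\hv\text{ for all }k<a\}.
\]
By \eqref{Eq: R}, if $g\in L$, then $g\sigma_s\in L$ and $b_a(g\sigma_s)=\prod_{i\in I_s}\tT_i\,b_a(g)$.

Let $d^k(g)=d(M)$ for $M\in Z_{b_k(g)}$. For $s\notin J$, the coordinate $d^k(g)_s$ depends only on the coset $c=gA_J$. We say that $c$ is \emph{capped} if $J$ is spherical and $d^k(g)_s=0$ for all $k<a$ and $s\notin J$.

\begin{lemma}\label{Lem: cap}
Let $c$ be a capped coset of type $J$. Then $c$ meets $L$, and any two elements of $c\cap L$ have a common lower bound in $c\cap L$.
\end{lemma}

\begin{proof}
Let $g\in c\setminus L$, and let $b_k(g)$ be its lowest entry other than $\hv$. A general module $M$ for this entry is supported on $I_J$, so $p=0$. As $w_J\varpi_j$ has nonpositive coordinates, $\mu_M(w_J\varpi_j)=0$ for all $j\in J$. Hence $b_k(g\Delta_J)=\hv$ by Lemma \ref{Lem: support}. Repeating this, we reach $L$.

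Next let $s,t\in J$ be distinct. We claim that
\begin{equation}\label{Eq: confluence}
g\sigma_s^{-1},\ g\sigma_t^{-1}\in L\quad\Longrightarrow\quad g\Delta_{\{s,t\}}^{-1}\in L.
\end{equation}
By \eqref{Eq: R}, the hypothesis implies that $g\in L$ and $\ep_i^*(b_a(g))=0$ for $i\in I_{\{s,t\}}$. Let $M$ be general for $b_a(g)^*$. It has no nonzero quotient supported on $I_{\{s,t\}}$, so Lemma \ref{Lem: support} for $\{s,t\}$ gives $u(\Sigma_wM)=w^{-1}u(M)$ for all reduced $w$ in $s,t$. For any module $M'$, the vector $u(\Sigma_sM')-su(M')$ is $e_s$ times the weighted multiplicity of $I_s$ in the head of $M'$, and likewise for $t$. Thus all these multiplicities vanish along a reduced word for the longest element. After applying $*$, this says that nothing is passed to the position $a-1$, which proves \eqref{Eq: confluence}.

Given $g_1,g_2\in c\cap L$, choose a common lower bound $g_-$ and a common upper bound $g_+$ in $c$. Consider the steps $g\to g\sigma_s^{-1}$ inside the finite set $L\cap[g_-,g_+]$. They are locally confluent by \eqref{Eq: confluence}, and they lead from $g_+$ to $g_1$ and to $g_2$. By Newman's lemma, $g_1$ and $g_2$ lead to a common element.
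\end{proof}

For a capped coset $c=gA_J$, let $p(c)$ be the vector that agrees with $d^a(g)$ outside $J$ and is harmonic on $J$, where now $f_s=\delta_{a,0}\sum_{i\in I_s}\omega_i$. By (C1) we have $p(c)\ge0$, as well as the maximum principle
\begin{equation}\label{Eq: max}
Cv\ge f\text{ on }J\text{ and }v\ge p(c)\text{ outside }J\quad\Longrightarrow\quad v\ge p(c).
\end{equation}
A \emph{facet} of $c$ is a capped coset $y=g'A_{J\setminus j}\subset c$ with $j\in J$. Its \emph{excess} is $e(y)=p(y)_j-p(c)_j$. We call $y$ \emph{negative} or \emph{nonpositive} according to its excess. A \emph{chain} is a sequence of facets in which consecutive terms intersect.

\begin{lemma}\label{Lem: local}
Suppose that a capped coset $c$ has a negative facet.
\begin{enumerate}
\item Any two negative facets of $c$ are joined by a chain of negative facets.
\item Every facet of excess $0$ meets a negative facet.
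\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the size of the type $J$. Suppose that $J$ is the union of two nonempty commuting subsets $J_1$ and $J_2$, and take $g\in c\cap L$. The facets of $c$ correspond to those of $gA_{J_1}$ together with those of $gA_{J_2}$, with the same excesses. Facets from different parts always meet, so the lemma follows by induction. We may therefore assume that $J$ is connected.

Let $g\in c\cap L$, and let $M$ be general for $b_a(g)$. The facets $g\sigma_wA_{J\setminus j}$, for $w\in\sW_J$ and $j\in J$, form the \emph{apartment} of $g$. Lemma \ref{Lem: support} gives, for any positive word $\beta$ in $J$,
\begin{equation}\label{Eq: excess}
e(g\sigma_wA_{J\setminus j})=\mu_M(w\varpi_j),\qquad
e(g\sigma_s\beta A_{J\setminus j})\le e(g\sigma_s^2\beta A_{J\setminus j}).
\end{equation}
Let $y$ be a nonpositive facet and $z$ a negative one. By Lemma \ref{Lem: cap}, there is $g_0\in c\cap L$ such that both meet $g_0A_J^+$.

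If $J=\{s\}$, put $e_n=e(\{g_0\sigma_s^n\})$. Convexity gives $e_n+e_{n+1}\ge0$, and $e_n\le e_{n+1}$ for $n\ge1$. So $e_m+e_n\ge0$ for $0\le m<n$. Hence $y=z$, and the lemma holds.

Now let $|J|\ge2$. Along a segment in the convex cone $\{\mu_M<0\}$, every face of the Coxeter complex that we meet has a negative vertex. So the negative facets of an apartment are joined by negative chains. In the same way, two nonpositive facets of an apartment are joined by a nonpositive chain if their rays are connected in $\{\mu_M\le0\}\setminus\{0\}$. This can fail only if that cone is a line.

Write $y=g_0\beta A_{J\setminus j}$ with $\beta$ positive. If $\beta$ is not of the form $\sigma_w$, then $\beta=\gamma\sigma_s^2\sigma_w$ with $\gamma$ positive and $sw>w$. The facet $y'=g_0\gamma\sigma_s\sigma_wA_{J\setminus j}$ is given by a shorter word, and $e(y')\le e(y)$ by \eqref{Eq: excess}. Both $y$ and $y'$ lie in the apartment of $g_0\gamma\sigma_s$, where they correspond to $sx$ and $x$ for $x=w\varpi_j$. Let $M$ be the module of this apartment.

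Suppose that $sx=-x$. Then $x$ is proportional to a row of $C_J$, so it has at least two nonzero coordinates. Since $\mu_M(\pm x)\le0$, the functional $x$ vanishes on every $u(N)$. Composition series show that the differences $u(M)-u(N)$ span a coordinate subspace of $\R^J$. Its annihilator contains $x$, so it has dimension at least $2$, and $\mu_M$ is linear on it. Thus $\{\mu_M\le0\}$ contains a half-plane and is not a line.

In all cases $y$ and $y'$ are joined by a nonpositive chain, and by a negative chain if $y$ is negative. By induction on the length of $\beta$, we can move $y$ and $z$ into the apartment of $g_0$ in this way. This proves (i). The cone $\{\mu\le0\}$ of that apartment has nonempty interior, so $y$ is joined to $z$ by a nonpositive chain in any case.

For (ii), it remains to show the following: if $y_1$ and $y_2$ are distinct intersecting facets of excess $0$ and $y_2$ meets a negative facet, then so does $y_1$. We have $p(y_2)=p(c)$. The facets of $y_2$ are its intersections with the other facets of $c$, and they have the same excesses. So we apply (ii) to the coset $y_2$ and its facet $y_1\cap y_2$.
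\end{proof}

\subsection{Harmonic heights}

Let $\cD_a$ be the graph whose vertices are the capped cosets, each joined to its facets. The \emph{harmonic height} of $c$ is $\eta(c)=\sum_sp(c)_s$. It takes only finitely many values below any bound. If $y$ is a facet of $c$, of type $J\setminus j$, then $p(y)-p(c)$ is a multiple of $C_J^{-1}e_j$. Hence the three numbers
\[
\eta(y)-\eta(c),\qquad e(y),\qquad(Cp(y))_j-f_j
\]
have the same sign. Let $\Low(c)$ be the set of neighbors of $c$ of smaller height.

\begin{lemma}\label{Lem: global}
Let $c\in\cD_a$, and let $\cD^<$ be the subgraph spanned by the vertices of height less than $\eta(c)$.
\begin{enumerate}
\item $\Low(c)$ lies in a single component of $\cD^<$.
\item If $c$ is a facet of $c'$ of excess $0$, then $\Low(c)$ and $\Low(c')$ are either both empty, or both nonempty and in the same component of $\cD^<$.
\end{enumerate}
\end{lemma}

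\begin{proof}
Write $c=gA_J$ and $p=p(c)$, and put $U=\{s\notin J\mid(Cp)_s>f_s\}$. By (C2), every component of $J\cup U$ that meets $U$ is spherical. So $J\cup U$ is spherical.

(i) The set $\Low(c)$ consists of the cosets $gA_{J\cup s}$ with $s\in U$ and the negative facets of $c$. By \eqref{Eq: max} with $v=p$, the following cosets lie in $\cD^<$:
\begin{itemize}
\item $gA_{J\cup\{s,s'\}}$, for $s,s'\in U$;
\item the intersection of two intersecting negative facets;
\item $g'A_{(J\cup s)\setminus t}$, for $s\in U$ and a negative facet $g'A_{J\setminus t}$.
\end{itemize}
Together with Lemma \ref{Lem: local} (i), these connect $\Low(c)$.

(ii) Write $c'=gA_{J\cup r}$. As $p(c')=p$, the set $U$ is the same for $c$ and $c'$. If $s\in U$, then $gA_{J\cup s}\in\Low(c)$ is adjacent to $gA_{J\cup\{r,s\}}\in\Low(c')$. If $g'A_{J\setminus t}$ is a negative facet of $c$, it is adjacent to the negative facet $g'A_{(J\cup r)\setminus t}$ of $c'$. If $c'$ has a negative facet, then so has $c$, by Lemma \ref{Lem: local} (ii).
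\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: free}]
By Lemma \ref{Lem: global}, a path in $\cD_a$ can be rerouted below its maximal height, provided that its endpoints are lower. So two vertices of height $0$ that are connected in $\cD_a$ are connected through vertices of height $0$. For $a<0$, these vertices span $\cD_{a+1}$.

Suppose that $\cb(g)=\cb^o$. Then $\{1\}$ and $\{g\}$ have height $0$ in every $\cD_a$. They are joined by a path of cosets of rank at most one, and this path lies in $\cD_a$ for $a\ll0$. It follows that they are joined in $\cD_0$ through vertices of height $0$. For $a=0$ we have $f>0$, so such vertices have type $\emptyset$, and no two of them are adjacent. Hence $g=1$.
\end{proof}

\section{The pure subgroup}\label{Sec: pure}

In this section, we pass from the crystal to an action on a commutative ring. In finite type, this action goes back to De Concini, Kac and Procesi \cite{DKP92}.

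\begin{prop}\label{Prop: pure}
The kernel $P$ of $A\xrightarrow{\theta}\bg\to W$ is residually torsion-free nilpotent.
\end{prop}

\begin{proof}
Let $\cO_1$ be the specialization of $A_q(\fn)$ at $q=1$, with rational coefficients. It is the graded dual of $U(\fn)$, a commutative graded domain, and it is a polynomial ring in $x_i$ over $\ker e_i'$. By Theorem \ref{Thm: KKOP} (ii), $T_i$ sends $\bigotimes_kx_i^{a_k}y_k$, with $y_k\in\ker e_i'$, to $\bigotimes_kS_i(y_k)x_i^{a_{k-1}}$. So $T_i$ specializes to an automorphism of the commutative ring $\bigotimes_k\cO_1$.

Multiplying together the factors of equal parity gives a surjection onto $\cO=\cO_1\otimes\cO_1$, and the $T_i$ descend to $\cO$. There $T_i$ exchanges $x_i\otimes1$ and $1\otimes x_i$, and acts by $S_i$ on $\ker e_i'$ in each factor. It preserves the augmentation ideal $\fm$. Grade $\cO$ by the root lattice $Q$, with opposite signs on the two factors. Then $T_i$ acts on degrees by $s_i$.

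We have $\fm/\fm^2=\fn^*\oplus\fn^*$. Let $\fn^{(i)}$ be the sum of the root spaces of $\fn$ other than that of $-\al_i$. The image of $\ker e_i'$ in $\fn^*$ is the dual of $\fn^{(i)}$. The symmetry $S_i$ preserves the bilinear form (\cite[38.2.1]{Lu93}), and it specializes to a standard lift of $s_i$ to the Kac--Moody algebra. So it acts on this dual by the contragredient of that lift. Consequently $T_i^2$ acts on $\fm/\fm^2$ by the sign character $(-1)^{(\al_i,\,\cdot\,)}$ of $Q$.

The kernel of $\bg\to W$ is normally generated by the $r_i^2$. Hence each $g\in P$ acts on $\fm/\fm^2$ by a sign character $\chi_g$, which we let act on $\cO$ through the grading. Since $P$ preserves the grading, $g\mapsto\chi_gT_{\theta(g)}$ is a homomorphism to the group of automorphisms of $\cO$ that are trivial on $\fm/\fm^2$. This group is residually torsion-free nilpotent, as it acts unipotently on the rational vector spaces $\cO/\fm^d$ and $\bigcap_d\fm^d=0$.

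Suppose that $g$ is in the kernel. The image of $G(\cb^o)$ in $\cO$ is $x_o\otimes1$, and $T_{\theta(g)}$ fixes it up to sign. Put $\cb=\theta(g)\cdot\cb^o$. By Theorem \ref{Thm: KKOP} (i), the image of $G(\cb)$ has the top term
\[
\prod_{k\text{ even}}G^{\rm up}(b_k)\ \otimes\prod_{k\text{ odd}}G^{\rm up}(b_k)\ne0.
\]
By part (iii) of that theorem, $\cb$ therefore has height $1$, so $\cb=\cb^o$. Theorem \ref{Thm: free}, applied to the reversed word of $g$, gives $g=1$.
\end{proof}

\section{Weyl groups as virtual retracts}\label{Sec: retract}

In this section, $W$ may be the Weyl group of any symmetric generalized Cartan matrix on a finite set $I$. Our goal is the following.

\begin{theorem}\label{Thm: retract}
There are a normal subgroup $W_0\subset W$ of finite index, a finitely generated right-angled Coxeter group $G$ and a subgroup $G_0\subset[G,G]$ of finite index such that $W_0$ is a retract of $G_0$.
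\end{theorem}

\subsection{The Niblo--Reeves complex}

Let $\Phi\subset Q$ be the set of real roots. Write $\al\le\beta$ if $w^{-1}\al>0$ implies $w^{-1}\beta>0$ for all $w\in W$. Distinct roots are comparable if and only if $(\al,\beta)\ge2$ (\cite{BH93}).

Let $X$ be the set of upward closed subsets $x\subset\Phi$ that contain exactly one root from each pair $\pm\al$ and differ from $\Phi^+$ in finitely many roots. Replacing a minimal root $\al$ of $x$ by $-\al$ gives a \emph{neighbor} of $x$. This makes $X$ a connected, locally finite graph, on which $W$ acts with finite stabilizers. The distance from $\Phi^+$ to $x$ is $|\Phi^+\setminus x|$ (\cite{NR03}).

Let $\cN$ be the set of $W$-conjugates of the minimal positive imaginary roots $\delta_K$ of the connected affine subdiagrams $K\subset I$. For $\delta\in\cN$, let $\Phi_\delta$ be the set of real roots of the corresponding affine subsystem. It is stable under $\al\mapsto\al\pm\delta$. We shall use the following facts.
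\begin{enumerate}[label=\rm(N\arabic*)]
\item If $\al\ne\beta$ and $(\al,\beta)=2$, then $\al-\beta\in\Z\delta$ and $\al,\beta\in\Phi_\delta$ for some $\delta\in\cN$.
\item A root orthogonal to $\delta$ lies in $\Phi_\delta$ or is orthogonal to $\Phi_\delta$.
\item If $\delta\ne\delta'$ and $(\delta,\delta')=0$, then $\Phi_\delta\perp\Phi_{\delta'}$.
\item If $\al\in\Phi_\delta$, $(\gamma,\delta)>0$ and $(\gamma,\al)\ge2$, then $\gamma\le\al$.
\end{enumerate}
To see them, take $\delta=\delta_K$. Then $(\delta,\al_i)\le0$ for all $i$, with equality exactly when $i\in K$ or $i$ is not adjacent to $K$. As roots have connected support, (N2) and (N3) follow. In (N1), $\al-\beta$ is an isotropic root, and we apply \cite[Proposition 5.7]{Kac}. In (N4), $w^{-1}\gamma<0$ for all $w\in W_K$, while $w^{-1}\al>0$ for some such $w$.

For $x\in X$ and $\al\in\Phi_\delta$, define $x_\delta(\al)\in\Z+\frac12$ by
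\[
\al-k\delta\in x\iff k<x_\delta(\al).
\]
The function $x_\delta$ is odd, and $x_\delta(\al+\delta)=x_\delta(\al)+1$. For a function $v$ on $\Phi_\delta$, put $\partial v(\al,\beta)=v(\al+\beta)-v(\al)-v(\beta)$ whenever $\al,\beta,\al+\beta\in\Phi_\delta$. We set
\[
|x|_\delta=\max|\partial x_\delta|,\qquad
X_\delta=\{x\in X\mid\gamma\notin x\text{ whenever }(\gamma,\delta)>0\},
\]
where an empty maximum is $0$. We say that $\delta$ is \emph{deep} for $x$ if $|x|_\delta>10$.

For $x\in X_\delta$ and an odd function $u\colon\Phi_\delta/\Z\delta\to\Z$, let $x+u$ agree with $x$ outside $\Phi_\delta$ and satisfy $(x+u)_\delta=x_\delta+u$. By (N2) and (N4), $x+u$ is upward closed, so it lies in $X_\delta$. In particular, the roots $\al\in\Phi_\delta$ with $x_\delta(\al)=\frac12$ are minimal in $x$. If $\al$ is one of them, so is $\delta-\al$. Thus
\begin{equation}\label{Eq: sum}
\text{$\delta$ is a sum of two minimal roots of $x$ whenever $x\in X_\delta$.}
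\end{equation}

\begin{lemma}\label{Lem: deep}
If $\delta$ is deep for $x$, then $x$ and all its neighbors lie in $X_\delta$. If moreover $x\in X_{\delta'}$, then $(\delta,\delta')=0$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in y\in X$ and $(\gamma,\delta)>0$. By (N4), a root $\al\in\Phi_\delta$ lies in $y$ if $(\gamma,\al)\ge2$, and does not if $(\gamma,\al)\le-2$. So $y_\delta$ is within $3$ of the linear function $(\gamma,\cdot)/(\gamma,\delta)$, and $|y|_\delta\le9$. Passing to a neighbor changes $|\cdot|_\delta$ by at most $1$, which gives the first assertion. It shows that all minimal roots of $x$ are orthogonal to $\delta$. The second assertion then follows from \eqref{Eq: sum}.
\end{proof}

\begin{lemma}\label{Lem: cofinite}
For each $\kappa$, the set $X^\kappa=\{x\in X\mid|x|_\delta\le\kappa\text{ for all }\delta\}$ is a finite union of $W$-orbits.
\end{lemma}

\begin{proof}
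We begin with a remark. Let $Y$ be a set of roots whose inner products lie in $\{-1,0,1,2\}$, and sort its elements by their inner products with a basis of its span chosen in $Y$. We get at most $4^{|I|}$ classes. The difference of two roots in one class is orthogonal to $Y$, so these roots have inner product $2$.

Let $x\in X^\kappa$ and $\al\notin x$. We first bound the size of
\[
Y=\{\beta\in x\mid(\beta,\al)=1,\ \al-\beta\in x\}.
\]
Let $\beta,\gamma\in Y$ and $\gamma'=\al-\gamma$. If $(\beta,\gamma)\ge3$, then $(\beta,-\gamma')\ge2$, and so $-\gamma'\le\beta$. Applying $s_\al$ gives $\gamma\le\beta-\al$, although $\gamma\in x$ and $\beta-\al\notin x$. Therefore $(\beta,\gamma)\le2$. Replacing $\gamma$ by $\gamma'$ gives $(\beta,\gamma)\ge-1$, and the remark applies. By (N1)--(N3), a class with more than one element lies in a single set $\beta+\Z\delta$, with $\al,\beta\in\Phi_\delta$. If $\beta$ and $\beta+k\delta$ belong to it, with $k>0$, then
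\[
x_\delta(\beta)>0,\qquad x_\delta(\al-\beta)>k,\qquad x_\delta(\al)<0.
\]
Hence $k<\kappa$, and $|Y|\le4^{|I|}(\kappa+1)$.

Put $N=\Phi^+\setminus x$ and $\nu=\sum_{\beta\in N}\beta$. Replacing $x$ by $s_ix$ replaces $\nu$ by $s_i\nu+\al_i$. Choose $x$ in its orbit so that $\hgt\nu$ is minimal. Then $(\nu,\al_i)\le1$ for all $i$, so $(\nu,\al)\le\hgt\al$ for all $\al>0$.

Let $\epsilon(\beta)=1$ if $\beta\in x$, and $\epsilon(\beta)=-1$ otherwise. For $\al>0$ we have
\begin{equation}\label{Eq: pairs}
\hgt\al-(\nu,\al)=\epsilon(\al)+\sum_{\{\beta,\beta'\}}(\beta,\al)\,\frac{\epsilon(\beta)+\epsilon(\beta')}2,
\end{equation}
where the sum is over the pairs with $\beta'=-s_\al\beta$, $(\beta,\al)>0$ and $\beta\ne\al$. Indeed, for $x=\Phi^+$ this holds because the positive roots made negative by $s_\al$ add up to $(\hgt\al)\,\al$. Both sides decrease by $(\beta,\al)$ when a positive root $\beta$ is replaced by $-\beta$.

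Take $\al\in N$. The pairs with $(\beta,\al)=1$ contribute at most $|Y|/2$. Every other pair has one member below $\al$, which is not in $x$, and one member above $\al$. It contributes at most $-2$ if the latter is in $N$, and $0$ otherwise. As the left side of \eqref{Eq: pairs} is nonnegative, at most $|Y|/4$ roots of $N$ lie above $\al$. So chains in $N$ have bounded length.

If $\beta,\gamma\in N$ and $(\beta,\gamma)\le-2$, then $-\gamma\le\beta$, which is impossible since $-\gamma\in x$. So incomparable roots of $N$ have inner product $0$ or $\pm1$, and the remark bounds the antichains. Thus $|N|$ is bounded in terms of $\kappa$, and local finiteness completes the proof.
\end{proof}

\subsection{Closing up the affine directions}

Let $L_\delta$ be the lattice of odd functions $\Phi_\delta/\Z\delta\to\Z$ that are orthogonal to the linear ones, for the standard inner product on functions. An odd additive function on a finite root system is linear. Hence $\partial$ is injective on $L_\delta$, and every $\partial x_\delta$ lies in the real span of $\partial L_\delta$.

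Fix an integer $m>20$. A \emph{move} is a step $x\to x+u$, where $\delta$ is deep for $x$ and $u\in mL_\delta$. Let $\sim$ be the equivalence relation generated by the moves, and put $\Omega=X/{\sim}$. If $x\in X_\delta$ and $0\ne u\in mL_\delta$, then $\delta$ is deep for $x$ or for $x+u$. So one of these two points moves to the other.

\begin{lemma}\label{Lem: Omega}\
\begin{enumerate}
\item Equivalent points lead by moves to a common point.
\item There is $\kappa$ such that every point leads by moves into $X^\kappa$.
\item $W$ acts on $\Omega$ with finitely many orbits and finite stabilizers.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{Lem: deep} and (N3), the systems $\Phi_\delta$ with $\delta$ deep for $x$ are mutually orthogonal. So there are finitely many, and moves in different ones commute. For the same reason, a move creates no new deep element. The results of two moves from $x$ in the same $\delta$ are equal or are related by a move. The moves therefore have the diamond property, which gives (i).

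For (ii), choose for each deep $\delta$ a move that minimizes $|x+u|_\delta$. The minimum is bounded independently of $x$ and $\delta$, since $\cN$ has finitely many orbits.

By Lemma \ref{Lem: cofinite}, $\Omega$ has finitely many orbits. For the stabilizers, it suffices to show that $\xi\cap X^\kappa$ is finite for each class $\xi$. Take $z\in\xi$ with the fewest deep elements. Every sequence of moves from $z$ can be reversed, so by (i) every $y\in\xi$ leads to $z$. Thus $z=y+\sum u_\delta$, where each $\delta$ is deep for $y$ and satisfies $z\in X_\delta$. By \eqref{Eq: sum}, there are finitely many such $\delta$. If $y\in X^\kappa$, then $|\partial u_\delta|\le\kappa+|z|_\delta$, which leaves finitely many $u_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: retract}]
Consider a move $x\to x+u$ in $\delta$, and a neighbor $x'$ of $x$ across the minimal root $\al$. By Lemma \ref{Lem: deep}, $x'\in X_\delta$ and $\al\perp\delta$. So $x'+u$ is a neighbor of $x+u$, across $\al$ or $\al-u(\al)\delta$, and $x'+u\sim x'$. This correspondence preserves inner products of minimal roots. Taking $m=21$, we see from Lemmas \ref{Lem: cofinite} and \ref{Lem: Omega} (ii) that these inner products are bounded in absolute value by a constant $b\ge2$, for all $x\in X$.

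Now fix $\ell>b+2$, and take $m=21\ell$. The \emph{color} of an edge of $X$ across $\al$ is the class of $\pm\al$ in $Q/\ell Q$. The correspondence above preserves colors. Let $G$ be the right-angled Coxeter group with a generator $t_c$ for each color $c$, where two generators commute if the inner product of their colors is $0$ or $\pm1$ modulo $\ell$.

Let $\al\ne\beta$ be minimal roots of $x$. If their colors commute, then $|(\al,\beta)|\le1$, so the two edges lie in a square. If their colors were equal, we would have $(\al,\beta)=-2$ and $\al+\beta\in\ell Q$. By (N1), $\al+\beta=k\delta$, and $x_\delta(\al)=x_\delta(\beta)=\frac12$ forces $k=1$. This is impossible because $\delta$ is primitive. So there is at most one edge of each color at $x$.

For $\xi\in\Omega$, put $\xi t_c=[x']$ if some $x\in\xi$ has an edge of color $c$ to $x'$, and $\xi t_c=\xi$ otherwise. By Lemma \ref{Lem: Omega} (i), if several colors occur at points of $\xi$, they occur together at one point of $\xi$. The same lemma shows that $t_c$ is a well-defined involution. Let $c$ and $c'$ be commuting colors. If both occur at $\xi$, the square gives $\xi t_ct_{c'}=\xi t_{c'}t_c$. If only $c$ occurs at $\xi$, then $c'$ does not occur at $\xi t_c$, again by the square, and both products equal $\xi t_c$. Thus $G$ acts on $\Omega$ from the right.

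Let $W(\ell)$ be the kernel of the action of $W$ on $Q/\ell Q$. It is torsion-free and preserves colors. So it acts on $\Omega$ freely, with finitely many orbits, and commutes with $G$. For $w=s_{i_1}\cdots s_{i_k}$, let $\iota(w)\in G$ be the product of the generators given by the colors of $\al_{i_1},s_{i_1}\al_{i_2},\dots$. This does not depend on the word, since the roots of a finite subsystem of rank two have commuting colors. The map $\iota$ is a homomorphism on $W(\ell)$, and $\xi_0\,\iota(w)=w\,\xi_0$ for $\xi_0=[\Phi^+]$.

The stabilizer $G_1$ of the orbit $W(\ell)\xi_0$ has finite index in $G$. The rule $\xi_0g=r(g)\xi_0$ defines a homomorphism $r\colon G_1\to W(\ell)$ with $r\iota=\mathrm{id}$. Take for $W_0$ the normal core in $W$ of $W(\ell)\cap\iota^{-1}([G,G])$, and put $G_0=[G,G]\cap r^{-1}(W_0)$.
\end{proof}

\section{Hecke algebras and torsion-free quotients}\label{Sec: Hecke}

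We retain $W$ and $W_0$ from Theorem \ref{Thm: retract}, and put $\overline W=W/W_0$. The group $W_0$ is torsion-free.

\subsection{Tame functions}

A module over a group $\Gamma$ is \emph{tame} if it is free of finite rank over $\Z$ and a subgroup of finite index acts unipotently. Let $\cF(\Gamma)$ be the ring of integer-valued matrix coefficients of tame modules. A function lies in $\cF(\Gamma)$ exactly when its right translates span a tame module. The ring is stable under left and right translations and under inversion.

If $\Gamma_1$ has finite index in $\Gamma$, then $\cF(\Gamma)$ is coinduced from $\cF(\Gamma_1)$. So the cohomology $H^*(\Gamma,\cF(\Gamma))$ does not change on passing to $\Gamma_1$. For a Coxeter group, we may choose $\Gamma_1$ to act freely on the Davis complex, which is contractible (\cite{Da08}). The cohomology is then computed by the \emph{tame cochains} on that complex, namely those $c$ for which $g\mapsto c(g\tau)$ lies in $\cF(\Gamma)$ for every cell $\tau$.

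\begin{prop}\label{Prop: acyclic}
We have $H^k(W,\cF(W))=0$ for all $k\ge1$.
\end{prop}

\begin{proof}
By Theorem \ref{Thm: retract} and functoriality, this group is a direct summand of $H^k(G,\cF(G))$. We use the Davis complex of $G$ whose cells are the Coxeter cubes. A tame cochain is a family $(c_T)$ in $\cF(G)$, indexed by the sets $T$ of commuting generators, with $c_T(xs)=-c_T(x)$ for $s\in T$. The differential is
\[
(dc)_T=\sum_{s\in T}\pm\,\partial_sc_{T\setminus s},\qquad\partial_sv(x)=v(xs)-v(x).
\]

Fix a generator $s$. Let $\rho\colon G\to G$ fix the other generators that commute with $s$ and kill all remaining generators, including $s$. For a function $v$ with $v(xs)=-v(x)$ and a word $x=x_1\cdots x_n$, put
\[
(I_sv)(x)=\sum_{j:\,x_j=s}v\bigl(x_1\cdots x_{j-1}\,\rho(x_{j+1}\cdots x_n)\bigr).
\]
The defining relations of $G$ do not change this sum. We have $\partial_sI_sv=v$. For a generator $t\ne s$, right translation by $t$ commutes with $I_s$ if $st=ts$, and fixes $I_sv$ otherwise.

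Let $V\subset\cF(G)$ be a tame submodule, and $V^-$ its $(-1)$-eigenspace for $s$. For $v\in V^-$ and $y\in G$, the formula gives $y\cdot I_sv-I_s(\rho(y)\cdot v)\in V$. So $V+I_sV^-$ is an extension by $V$ of a quotient of the tame module $\rho^*V^-$. Thus $I_s$ preserves tameness.

Let $c$ be a cocycle of positive degree. Put $c'_T=\pm I_sc_{T\cup s}$ if $s\notin T$ and $T\cup s$ is a commuting set, and $c'_T=0$ otherwise. With suitable signs, $c-dc'$ vanishes on all sets that contain $s$. Suppose that $c$ already vanishes on all sets that contain another generator $t$. Then $\partial_tc_T=0$ whenever $T\cup t$ is a commuting set, because $dc=0$. The properties of $I_s$ now show that $dc'$ also vanishes on all sets that contain $t$. Treating the generators one at a time, we find that $c$ is a coboundary.
\end{proof}

From now on we write $\cF=\cF(W)$. For a tame module $V$, the $W$-module $V^*\otimes\cF$ is a direct sum of copies of $\cF$. Hence $\Ext^k_W(V,\cF)=0$ for $k\ge1$. The same holds for the module $\Z^W$ of all functions, and every $W$-map $V\to\Z^W$ has image in $\cF$. It follows that
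\begin{equation}\label{Eq: ext}
\Hom_W(V,\Z^W/\cF)=\Ext^1_W(V,\Z^W/\cF)=0.
\end{equation}

\subsection{Deformation to the Hecke algebra}

Let $H$ be the Hecke algebra of $W$ over $\Z[h]$, with standard basis $\{\tau_w\}$ and quadratic relations
\[
(\tau_i-1-h)(\tau_i+1)=0.
\]
It is free over $\Z[h]$, and $H/hH=\Z[W]$. The group $\bg$ acts, by $r_i\mapsto\tau_i$, on every $H$-module on which $h$ is nilpotent. We call such a module \emph{tame} if it is free of finite rank over $\Z$ and the preimage in $\bg$ of some subgroup of finite index in $W$ acts unipotently.

Consider the $H$-bimodule $E=\Hom_\Z(H,\Z)$. Multiplication by $h$ is surjective on $E$, with kernel $\Z^W$. Put
\[
\cM=\{\varphi\in E\mid\text{the left module }H\varphi\text{ is tame}\}.
\]
This is a sub-bimodule, and the kernel of $h$ on it is $\cF$.

\begin{lemma}\label{Lem: deform}
Multiplication by $h$ is surjective on $\cM$.
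\end{lemma}

\begin{proof}
Let $V$ be a tame $W$-module. On an extension of $H$-modules of $V$ by $\Z^W/\cF$, multiplication by $h$ induces a $W$-map $V\to\Z^W/\cF$. By \eqref{Eq: ext}, this map is zero and the extension splits. A tame $H$-module $M$ is filtered by the kernels of the powers of $h$, with tame $W$-modules as quotients. Hence $\Ext^1_H(M,\Z^W/\cF)=0$.

Let $M\subset\cM$ be tame. We conclude that $h^{-1}(M)\subset E$ has a submodule $M'$ that is an extension of $M$ by $\cF$. Lift a $\Z$-basis of $M$ to $M'$. The images of the lifts under $h$ and the $\tau_i$ are integral combinations of the lifts, up to finitely many elements of $\cF$. These elements lie in a tame submodule $V\subset\cF$. Then $V$ and the lifts span a tame $H$-module that $h$ maps onto $M$.
\end{proof}

\begin{prop}\label{Prop: no torsion}
For every prime $p$, there is a tame $H$-module $M$ with the following property: if $g\in\bg$ and $g^p$ acts trivially on $M$, then $g$ has trivial image in $\overline W$.
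\end{prop}

\begin{proof}
Suppose not. Put $\cM_p=\cM/p\cM$ and $\cF_p=\cF/p\cF$. By Lemma \ref{Lem: deform}, $h$ is surjective on $\cM_p$, with kernel $\cF_p$. It is also locally nilpotent.

Consider the tame left submodules $M\subset\cM$ that contain the functions on $\overline W$. They form a directed family with union $\cM$, and their images in $\cM_p$ are finite. On each image, some element of $\bg$ that is nontrivial in $\overline W$ induces an automorphism of order $p$. An inverse limit of nonempty finite sets is nonempty. So there is an automorphism $\gamma$ of $\cM_p$ of order $p$ that agrees with an element of $\bg$ on every finite subset, and that acts on the functions on $\overline W$ by a translation of order $p$. It commutes with the right action of $H$. We write $\widehat H^*$ for the Tate cohomology of $\langle\gamma\rangle$.

On $\cF_p$, the map $\gamma$ is a ring automorphism that freely permutes the characteristic functions of the cosets of $W_0$. So $\cF_p$ is a free $\Fp\langle\gamma\rangle$-module. The kernels of the powers of $h$ filter $\cM_p$ by copies of $\cF_p$, and therefore
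\begin{equation}\label{Eq: Tate}
\widehat H^*(\cM_p)=0.
\end{equation}

For $K\subset I$ with $W_K$ finite, put
\[
z_K=\sum_{w\in W_K}\tau_w,\qquad\pi_K=\sum_{w\in W_K}(1+h)^{\ell(w)}\in\Fp[h].
\]
The polynomial $\pi_K$ is monic, hence nonzero. Let $\cM_p^K$ be the set of $\varphi\in\cM_p$ with $\varphi\tau_i=(1+h)\varphi$ for all $i\in K$. Multiplication by $\pi_K$ on $\cM_p^K$ is the composition of the inclusion into $\cM_p$ with right multiplication by $z_K$. By \eqref{Eq: Tate}, $\pi_K$ annihilates $\widehat H^*(\cM_p^K)$.

The group $W_K$ embeds in $\overline W$, so $\cF$ is a free $\Z[W_K]$-module. Its invariants thus reduce modulo $p$ onto the invariants of $\cF_p$, which are $\cF_pz_K$. Using Lemma \ref{Lem: deform} and induction on the power of $h$ that kills an element, we obtain $\cM_p^K=\cM_pz_K$. In particular, $h$ is surjective on $\cM_p^K$.

Now form the finite complex
\[
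\mathcal C^k=\bigoplus_{K_0\subsetneq\dots\subsetneq K_k}\cM_p^{K_0},
\]
with the simplicial differential. Here the sum is over chains of subsets of $I$ that generate finite groups, the empty set included. Multiplication by $h$ is surjective on $\mathcal C^\bullet$. Its kernel is the reduction modulo $p$ of the complex of tame cochains on the simplicial Davis complex of $W$. By Proposition \ref{Prop: acyclic}, this kernel has cohomology $\Fp$ in degree $0$ and none in other degrees.

It follows that $h$ is injective on $H^k(\mathcal C^\bullet)$ for $k\ge1$. As $h$ is locally nilpotent, these groups vanish. It also follows that $h$ is surjective on $D=H^0(\mathcal C^\bullet)$, with one-dimensional kernel. Hence $D\cong\Fp((h))/\Fp[[h]]$. The map $\gamma$ acts on $D$ by a power series whose $p$th power is $1$, so it acts trivially. Thus $\widehat H^0(D)=D$.

On the other hand, $\mathcal C^\bullet$ is a finite resolution of $D$, so a product of polynomials $\pi_K$ annihilates $\widehat H^*(D)$. No nonzero polynomial annihilates $D$. This contradiction proves the proposition.
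\end{proof}

\begin{theorem}\label{Thm: quotient}
The homomorphism $\bg\to\overline W$ factors through a torsion-free elementary amenable quotient of $\bg$.
\end{theorem}

\begin{proof}
Let $M$ be the direct sum of the modules of Proposition \ref{Prop: no torsion} for the primes dividing $|\overline W|$. Choose a subgroup $W_1\subset W_0$, normal and of finite index in $W$, whose preimage in $\bg$ acts unipotently on $M$.

Apply Theorem \ref{Thm: Schreve} to $G_0\to W_0\to W_0/W_1$, and restrict to $W_0$. We obtain a normal subgroup of $W_0$, contained in $W_1$, with torsion-free elementary amenable quotient. Let $N$ be the intersection of its finitely many conjugates in $W$. Then $W_0/N$ is still torsion-free and elementary amenable.

Let $\Gamma$ be the image of $\bg$ in $W/N\times\mathrm{GL}(M)$. Its projection to the second factor is virtually nilpotent, so $\Gamma$ is elementary amenable. Suppose that $g\in\bg$ has an image of prime order in $\Gamma$. By the choice of $M$, the element $g$ is trivial in $\overline W$. Its image in $W/N$ then lies in the torsion-free group $W_0/N$, and so is trivial. Since $N\subset W_1$, the element $g$ acts unipotently on $M$. A unipotent automorphism of finite order is trivial, which is a contradiction.
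\end{proof}

\section{The strong Atiyah conjecture}\label{Sec: main}

We return to the Artin group $A$ and its unfolding from Section \ref{subsec: unfold}.

\begin{theorem}\label{Thm: main}
Let $A$ be the Artin group of any Coxeter matrix on a finite set.
\begin{enumerate}
\item There is a normal subgroup $K\subset A$ such that $A/K$ is torsion-free and elementary amenable, and $K$ is an extension of one residually torsion-free nilpotent group by another. In particular, $K$ is locally indicable.
\item $A$ satisfies the strong Atiyah conjecture over $\C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be the kernel of $A\xrightarrow{\theta}\bg\to\Gamma$, where $\Gamma$ is the quotient given by Theorem \ref{Thm: quotient}. Then $A/K$ is a subgroup of $\Gamma$. The image of $K$ in $W$ lies in $W_0$, which embeds in $G_0$ and is therefore residually torsion-free nilpotent. The kernel $K\cap P$ has the same property by Proposition \ref{Prop: pure}. Residually torsion-free nilpotent groups are locally indicable, and local indicability passes to extensions. This proves (i). Part (ii) follows from Theorems \ref{Thm: JL} and \ref{Thm: Linnell}.
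\end{proof}

\begin{corollary}\label{Cor: division}
For every field $\mathbf k$, the group algebra $\mathbf k[A]$ embeds in a division ring.
\end{corollary}

\begin{proof}
Residually torsion-free nilpotent groups are bi-orderable, so their crossed products have Hughes-free division rings of fractions. This property passes to extensions (\cite{Hu72}). Hence $\mathbf k[K]$ has a Hughes-free division ring of fractions $\mathbb D$. Since $\mathbb D$ is unique (\cite{Hu70}), conjugation by $A$ extends to it, and $\mathbf k[A]$ embeds in a crossed product $\mathbb D*(A/K)$. A crossed product of a division ring with a torsion-free elementary amenable group is an Ore domain (\cite{KLM88}).
\end{proof}

\end{document}
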